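\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[Density of braid groups]{Density of braid groups in the hamiltonian groups\\ of certain moduli spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a sphere with $n\ge4$ punctures, let $\Gamma$ be its pure mapping class group, and let $N$ be the moduli space of flat $\SU(r)$-connections on $\Sigma$, $r\geq 2$, with holonomies around the punctures in prescribed conjugacy classes. We show that, for a non-empty open set of conjugacy classes, the image of $\Gamma$ is dense, for the $C^\infty$ topology, in the group of all hamiltonian diffeomorphisms of $N$. For $r=2$ this holds near the origin on every ray of conjugacy classes which avoids the reducible connections and for which $N$ is non-empty. In these cases the orbit closures and the invariant measures on all powers of $N$ are thereby determined. The proof rests on a general criterion: analytic symplectic diffeomorphisms close to the identity generate a dense group as soon as their first order terms are bracket generating on pairs of distinct points. As an example we obtain dense actions of pure braid groups on all complex projective spaces.
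\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a closed symplectic manifold and let $\Ham(X)$ be its group of hamiltonian diffeomorphisms. We call a subgroup \emph{dense} when every hamiltonian diffeomorphism is a limit of its elements, uniformly on $X$ and with all derivatives. A dense subgroup has the same invariant closed sets, measures and tensors as $\Ham(X)$, on $X$ and on every power of $X$. The aim of this paper is to show that mapping class groups, acting on moduli spaces of flat connections, can be dense.

These moduli spaces carry a symplectic structure, and the diffeomorphisms of the underlying surface act on them through a countable group of algebraic transformations. For closed surfaces, Huebschmann \cite{Hu} constructed the appropriate algebras of smooth functions and showed that, locally, they are those of symplectic quotients of finite dimensional representations. After his Theorem 3.8 he observes that the diffeomorphisms of the surface preserve these smooth structures, and he leaves the action for later study. We ask what the closure of this action is.

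The known results say that the orbits are large. The action is ergodic, by work of Goldman \cite{Go} and Pickrell--Xia \cite{PiX}; for subgroups see \cite{FM}, \cite{Bo}, \cite{MW}. In rank two there are descriptions of orbit closures \cite{PrX} and, in certain cases in genus zero, of invariant measures \cite{CDM}, \cite{BM}. For the sphere with four punctures, where the action is the monodromy of the sixth Painlev\'e equation, Cantat--Loray \cite{CL} determined its Zariski closure as a pseudogroup. Closest to our subject is the work of Rebelo--Roeder \cite{RR}. For an open set of parameters in the same case, they find non-trivial mapping classes which converge to the identity on an open part of the complex moduli space. On the other hand, the image of the mapping class group can be a discrete group of diffeomorphisms. This happens for five traceless $\SU(2)$-holonomies on a sphere, by Seidel \cite{Se}, and for rank two and odd degree on a closed surface, by Daemi--Scaduto \cite{DS}: there the group even injects into the symplectic mapping class group.

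We consider the sphere with $n\geq4$ punctures and the group $\SU(r)$, so that the action is the monodromy of the Schlesinger equations on unitary monodromy data. We show that \emph{for every $n$ and $r$ there is a non-empty open set of conjugacy classes for which the pure mapping class group is dense in the hamiltonian group of the whole moduli space}. This may be viewed as the classical counterpart of the theorem of Freedman--Larsen--Wang \cite{FLW} on the density of the Jones representations in unitary groups. Our conjugacy classes are close to the identity; by Seidel's result some restriction is unavoidable. For $r=2$ every direction of approach which avoids the reducible connections is allowed. For $r\geq3$ we treat only an open set of directions, and in neither case do we determine how far from the identity the density persists.

The paper is arranged as follows. Section 1 collects estimates for analytic maps near the identity. In Section 2 we compute the first order term of the action on the local model at the trivial connection, a symplectic quotient of a product of adjoint orbits. Section 3 contains the \emph{first main result}, Theorem \ref{main}. In Section 4 we introduce norms of Gevrey type and show how to write an oscillating function as a sum of Poisson brackets of functions with half its frequency. In Section 5 we prove the \emph{second main result}, Theorem \ref{crit}, a density criterion valid on every closed simply connected analytic symplectic manifold. In Section 6 we verify its hypothesis for the local models, and this completes the proof of Theorem \ref{main}. Section 7 lists consequences for the dynamics, and Section 8 treats the example of complex projective space.

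The criterion is an infinite dimensional analogue of a theorem of Kuranishi \cite{Ku} on semisimple Lie groups. That iterated commutators of analytic maps near the identity converge to the identity was shown by Ghys \cite{Gh}. Nakai \cite{Nk} and Loray--Rebelo \cite{LR} obtained flows from such sequences, in dimension one or with the help of a contracting element, which a symplectic group cannot have. We use instead a recursion modelled on that of Solovay and Kitaev \cite{DN}, in which the number of controlled frequencies grows at each step. The losses are made summable as in KAM theory.

\section{Preliminaries}

Let $X$ be a closed connected simply connected real analytic manifold of dimension $2p>0$, with an analytic symplectic form $\omega$. We write $X_f=\{f,\cdot\}$ and choose signs so that $\{f,g\}\,\omega^p=p\,df\wedge dg\wedge\omega^{p-1}$. Since $X$ is simply connected, $\Ham(X)$ is open and closed in the group of symplectic diffeomorphisms.

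Embed $X$ analytically in the cube $(-1,1)^K$, with coordinates $y_1,\dots,y_K$, and give it the induced metric. For small $\rho>0$, the \emph{tube} $X_\rho$ is the set of points of the complexification of $X$ in $\C^K$ at distance less than $\rho$ from $X$. We write $\|u\|_\rho$ for the supremum on $X_\rho$ of the holomorphic extension of $u$. The Green operator of the Laplacian preserves analyticity. By the theorems of Baire and of the closed graph, it therefore maps bounded holomorphic forms on a given tube boundedly to such forms on some smaller tube.

We write an analytic diffeomorphism as $\gamma=\id+u$, where $u$ has values in $\R^K$, and we denote by $Y$ the tangential part of $u$. Put $(\gamma_1,\gamma_2)=\gamma_2\gamma_1\gamma_2^{-1}\gamma_1^{-1}$. Fix a small $\rho$. Throughout, $C$ denotes a constant which may change from line to line.

\begin{lemma}\label{calc}
Let $\rho/2\le\rho_1-\tau<\rho_1\le3\rho$. Let $\gamma_i=\id+u_i$ and $s_i=\|u_i\|_{\rho_1}$, and suppose that $s=\sum s_i\le\tau/C$. Then a product $\gamma=\gamma_1^{\pm1}\cdots\gamma_l^{\pm1}$ satisfies
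$$
\|\gamma-\id\|_{\rho_1-\tau}\le s,\qquad \Big\|\gamma-\id-\sum\pm u_i\Big\|_{\rho_1-\tau}\le Cs^2/\tau .
$$
Moreover
$$
\|(\gamma_1,\gamma_2)-\id-[Y_1,Y_2]\|_{\rho_1-\tau}\le Cs_1s_2s/\tau^2,\qquad \|(\gamma_1,\gamma_2)-\id\|_{\rho_1-\tau}\le Cs_1s_2/\tau .
$$
\end{lemma}

\begin{proof}
By Cauchy's inequalities, the first and second derivatives of $u_i$ on $X_{\rho_1-\tau/2}$ are bounded by $Cs_i/\tau$ and $Cs_i/\tau^2$. Hence the inverses exist on the tubes in question. All partial products move points by at most $s$, and the first two estimates follow by telescoping. Next, $u_i=Y_i+O(s_i^2)$, and
$$
\gamma_2\gamma_1-\gamma_1\gamma_2=(u_2\circ\gamma_1-u_2)-(u_1\circ\gamma_2-u_1).
$$
Apply Taylor's formula and compose with $(\gamma_1\gamma_2)^{-1}$.
\end{proof}

Suppose now that $\gamma$ preserves $\omega$. The Hodge decomposition of $\iota_Y\omega$ has an exact part, which corresponds to a hamiltonian vector field. Let $h(\gamma)$ be its hamiltonian of mean zero; it depends linearly on $u$. The equation $\gamma^*\omega=\omega$ shows that $d\iota_Y\omega$ is of second order in $u$, and there are no harmonic $1$-forms. This gives the first of the following estimates, and Lemma \ref{calc} then gives the other two:
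\begin{equation}\label{ham}
\begin{gathered}
\gamma_1-\id=X_{h(\gamma_1)}+O(s^2),\qquad h(\gamma_1\cdots\gamma_l)=\sum h(\gamma_i)+O(s^2),\\
h\big((\gamma_1,\gamma_2)\big)=\{h(\gamma_1),h(\gamma_2)\}+O(s^3).
\end{gathered}
\end{equation}
Here $s=\sum\|\gamma_i-\id\|_\rho$ is small, and the errors are measured on a fixed smaller tube.

We shall also use the convergence of Euler's method. If $\epsilon_j\to0$ and $\gamma_j=\id+\epsilon_j(Y+o(1))$ in $C^\infty$, then $\gamma_j^{\lfloor1/\epsilon_j\rfloor}$ converges in $C^\infty$ to the time one map of $Y$.

\section{The derivative of the braid action}

Let $G=\SU(r)$, with Lie algebra $\g$ and an invariant scalar product, and let $n\geq4$. Let $\lambda=(\lambda_1,\dots,\lambda_n)$ consist of non-zero elements of the closed Weyl chamber, with adjoint orbits $\cO_1,\dots,\cO_n$. When $\lambda$ is varied, each $\lambda_i$ is to stay in its open face of the chamber. The moduli space of flat connections on the $n$-punctured sphere with these local data is
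$$
N(\lambda)=\{(g_1,\dots,g_n);\ g_i\in\exp\cO_i,\ g_1\cdots g_n=1\}/G .
$$
The pure mapping class group $\Gamma$ of the punctured sphere acts on it and preserves its symplectic structure \cite{GHJW}, \cite{AMM}. The \emph{local model} is the symplectic quotient
$$
X(\lambda)=\{(x_1,\dots,x_n);\ x_i\in\cO_i,\ x_1+\dots+x_n=0\}/G .
$$
We call $\lambda$ \emph{regular} when the equation $\sum x_i=0$ has solutions and each of them has stabilizer the centre of $G$. Then $X(\lambda)$ is a closed analytic symplectic manifold. It is connected, and it is simply connected because reduction of a closed manifold by a compact connected group does not change the fundamental group \cite{Li}. On it we have the functions
$$
H_{ij}=\langle x_i,x_j\rangle,\qquad 1\le i<j\le n .
$$
They satisfy the infinitesimal braid relations of Kohno \cite{Ko}. For $r=2$ their flows are the bending flows of Kapovich--Millson \cite{KM}. Let $A_{ij}$ be the standard pure braid generators; their images generate $\Gamma$.

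\begin{proposition}\label{der}
Let $\lambda$ be regular. For $\lambda'$ near $\lambda$ and small $t>0$, the space $N(t\lambda')$ can be identified with $X(\lambda)$ so that the following holds. Its symplectic form is $t\,\omega_{t,\lambda'}$, where $\omega_{t,\lambda'}$ and the maps $A_{ij}$ are jointly analytic in the point and in $(t,\lambda')$ near $(0,\lambda)$. The form $\omega_{0,\lambda}$ is that of $X(\lambda)$, and
$$
A_{ij}=\id\pm t\big(X_{H_{ij}}+O(t+|\lambda'-\lambda|)\big)
$$
on a fixed tube.
\end{proposition}

\begin{proof}
Put $g_i=\exp(tx_i)$. The relation becomes $t^{-1}\log(g_1\cdots g_n)=0$. Its left side is analytic at $t=0$, with value $\sum x_i$, and by regularity it is a submersion along its zero set. The quotients therefore form a proper analytic family of manifolds, with fibre $X(\lambda')$ over $(0,\lambda')$. An analytic connection trivializes this family near $(0,\lambda)$.

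By \cite{AMM}, the symplectic form is induced by a sum of terms of two kinds. There is one term for each conjugacy class; on the vector fields generated by $\xi,\zeta\in\g$ it takes the value
$$
\tfrac12\langle\Ad_{g_i}\xi,\zeta\rangle-\tfrac12\langle\Ad_{g_i}\zeta,\xi\rangle=t\langle x_i,[\xi,\zeta]\rangle+O(t^2).
$$
The other terms are products of two Maurer--Cartan forms and are $O(t^2)$. This proves the assertion about the form.

By Artin's formulas \cite{Bi}, $A_{ij}$ conjugates $g_i$ and $g_j$ by $(g_ig_j)^{\pm1}$, conjugates the $g_k$ with $i<k<j$ by a commutator, and fixes the others. To first order it thus adds $\pm t[x_j,x_i]$ to $x_i$ and $\pm t[x_i,x_j]$ to $x_j$. This is the hamiltonian vector field of $\pm tH_{ij}$.
\end{proof}

\section{The first main result}

We call a regular $\lambda$ \emph{universal} when there is an $\epsilon>0$ such that, for $|\lambda'-\lambda|<\epsilon$ and $0<t<\epsilon$, the image of $\Gamma$ is a dense subgroup of $\Ham(N(t\lambda'))$.

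For $r=2$, the space $X(\lambda)$ consists of the closed polygons in $\R^3$ with side lengths $|\lambda_i|$, up to rotation. Regularity means that it is non-empty and that no sum $\sum\pm|\lambda_i|$ vanishes.

For $r\geq3$, we call $(\lambda_2,\dots,\lambda_n)$ \emph{generic} when $x_2+\dots+x_n=0$ has a solution with $x_i\in\cO_i$ and when the only rational linear relations between the eigenvalues of $\lambda_2,\dots,\lambda_n$ are those which follow from the vanishing of the traces. Such tuples exist. Indeed, take a solution which consists of regular elements and has finite stabilizer. The sum map is a submersion there, so all nearby orbits contain solutions.

\begin{theorem}\label{main}
Let $n\geq4$.
\begin{enumerate}
\item For $G=\SU(2)$, every regular $\lambda$ is universal.
\item For $G=\SU(r)$, $r\geq3$, let $(\lambda_2,\dots,\lambda_n)$ be generic and let $\lambda_1$ not be conjugate to $-\lambda_1$. Then $(\varepsilon\lambda_1,\lambda_2,\dots,\lambda_n)$ is regular and universal for all small $\varepsilon>0$.
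\end{enumerate}
In particular, for every $r\geq2$ and $n\geq 4$ there is a non-empty open set of $n$-tuples of conjugacy classes for which $\Gamma$ acts on the moduli space as a dense group of hamiltonian diffeomorphisms.
\end{theorem}

\noindent\emph{Remarks about the proof.}
We say that a Lie algebra $\cL$ of functions on $X$ satisfies the \emph{two point condition} when, for all $x\ne x'$, the vectors $(X_H(x),X_H(x'))$, $H\in\cL$, fill $T_xX\oplus T_{x'}X$. In Section 6 we show that the Lie algebra generated by the $H_{ij}$ satisfies this condition.

From this and Proposition \ref{der} it is not hard to approximate a given hamiltonian diffeomorphism up to an error which tends to zero with $t$. The theorem asserts that the error can be made arbitrarily small while $t$ stays \emph{fixed}. That step is the subject of Sections 4 and 5.

\section{Functions of Gevrey type}

We return to the setting of Section 1. For a $2\pi$-periodic function $F$ on $\R^K$, with values in $\R$ or in $\R^K$, put
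$$
|F|_\sigma=\sum_{\xi\in\mathbb Z^K}|\widehat F(\xi)|\,e^{\sigma\sqrt{|\xi|}},\qquad 0\le\sigma\le2,
$$
where we also sum over the components. We say that $F$ has \emph{degree} at most $k$ when only frequencies with $|\xi|\le k$ occur. These norms are submultiplicative, and $|\partial_aF|_{\sigma-\tau}\le C\tau^{-2}|F|_\sigma$. Let $\kappa=\sqrt2-1$. By convexity $\sqrt{a+b}\le\sqrt a+\kappa\sqrt b$ for $a\geq b\geq0$, whence
\begin{equation}\label{tame}
|FF'|_\sigma\le|F|_\sigma|F'|_{\kappa\sigma}+|F|_{\kappa\sigma}|F'|_\sigma .
\end{equation}

We use the Gevrey class of order $3/2$, which we call simply the Gevrey class. It contains the analytic functions and admits cutoff functions. It is stable under products, analytic maps and integration over a parameter, and it is preserved by the Green operator; see \cite[Sections 8.4 and 8.6]{Ho}. Extend a function $f$ on $X$ to a periodic function $\widetilde f$ by composing with the normal retraction and multiplying by a fixed Gevrey cutoff function. When $f$ is Gevrey, the Fourier coefficients of $\widetilde f$ are $O(\exp(-c|\xi|^{2/3}))$, so that $|\widetilde f|_2$ is finite. By the closed graph theorem, $|\widetilde f|_2\le C\|f\|_{\rho'}$ for each fixed $\rho'>0$.

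For a $1$-form $\alpha$ on $X$, define a function $\delta\alpha$ of mean zero by $(\delta\alpha)\,\omega^p=-p\,d\alpha\wedge\omega^{p-1}$. Thus $\delta(g\,df)=\{f,g\}$. Put $D_a=\{y_a,\cdot\}$ and, for $F$ with values in $\R^K$,
$$
\delta F=\delta\Big(\sum F_a\,dy_a\Big)=\sum D_a(F_a|_X).
$$
This operator has a right inverse $R$, defined as follows. Given $f$, with mean $\bar f$, solve $d\beta=(f-\bar f)\omega^p$ by means of the Green operator. Write $\beta=-p\,\alpha\wedge\omega^{p-1}$, and let $(Rf)_a$ be the extension of $\langle\alpha,dy_a\rangle$. Then
\begin{equation}\label{R}
\delta Rf=f-\bar f,\qquad |Rf|_2\le C\|f\|_{\rho'}
\end{equation}
for each fixed $\rho'>0$, and $|Rf|_2$ is finite for every Gevrey function $f$.

The bracket lifts as well. The function $\delta F$ is the restriction of $\widetilde\delta F=\sum\widetilde{\{y_a,y_b\}}\,\partial_bF_a$. Put $(F*F')_a=(\partial_a\widetilde\delta F)\,\widetilde\delta F'$. Then $\{\delta F,\delta F'\}=\delta(F*F')$ and, by \eqref{tame},
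\begin{equation}\label{star}
|F*F'|_{\sigma-\tau}\le C\tau^{-6}\big(|F|_\sigma|F'|_{\kappa\sigma}+|F|_{\kappa\sigma}|F'|_\sigma\big).
\end{equation}

\begin{lemma}\label{half}
For all $a$, all $\xi\in\mathbb Z^K$ and all $\theta\in\R$, the function $D_a\cos(\xi\cdot y+\theta)$ is a sum of at most $C$ brackets $\{\delta F,\delta F'\}$ in which
$$
|F|_\sigma,\ |F'|_\sigma\le Ce^{\sigma\sqrt{|\xi|/2}}\qquad\text{for all }0\le\sigma\le2 .
$$
\end{lemma}

\begin{proof}
For functions $f,g,v$ and a vector field $D$ we have
\begin{equation}\label{cubic}
\sum_{j=0}^3(-1)^j\binom3j\{D(v^{3-j}f),D(v^jg)\}=-6\,\{v,(Dv)^2fg\}.
\end{equation}
To see this, put $B(f\otimes g)=\{f,g\}$ and $V=v\otimes1-1\otimes v$. By the Leibniz rule, $B(V\cdot f\otimes g)=\{v,fg\}$. Hence $B$ vanishes on the multiples of $V^2$. Modulo such multiples, $(D\otimes D)(V^3\cdot f\otimes g)$ equals $-6V\cdot(fDv)\otimes(gDv)$. Applying $B$ gives \eqref{cubic}.

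The function $w_b=\sum_c(D_cy_b)^2$ is positive wherever $dy_b\neq0$ on $X$. So the forms $w_b\,dy_b$ span the cotangent bundle, and $dy_a=\sum_bc_{ab}w_b\,dy_b$ with analytic coefficients $c_{ab}$. Multiplying by $fg$ and applying $\delta$, we find
$$
D_a(fg)=\sum_{b,c}\{y_b,(D_cy_b)^2c_{ab}fg\}.
$$
By \eqref{cubic}, this is a finite sum of brackets $\{D_c(\varphi f),D_c(\psi g)\}$, where the analytic functions $\varphi,\psi$ do not depend on $f$ and $g$.

Now write $\xi=\xi'+\xi''$, with integer vectors within distance $\sqrt K$ of $\xi/2$. The addition theorem expresses $\cos(\xi\cdot y+\theta)$ as a sum of two products $fg$ of pure waves with frequencies $\xi'$ and $\xi''$. Let $F$ and $F'$ have $c$-th components $\widetilde\varphi f$ and $\widetilde\psi g$, and other components zero.
\end{proof}

The operators $h$ and $R$ and the functions $\varphi,\psi$ are built from $\omega$ by pointwise analytic operations and fixed linear operators. They therefore depend continuously on $\omega$. In particular, the constants in \eqref{ham}, \eqref{R}, \eqref{star} and Lemma \ref{half} can be chosen uniformly for all symplectic forms $\omega'$ with $\|\omega'-\omega\|_{3\rho}$ small.

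\begin{lemma}\label{dense}
Let $\cL$ be a Lie algebra of functions which, together with their hamiltonian vector fields, extend holomorphically to $X_{3\rho}$. Suppose that $\cL$ satisfies the two point condition. Then for every analytic function $f$ there are $H\in\cL$ with $|R(H-f)|_2$ arbitrarily small.
\end{lemma}

\begin{proof}
Let $H_1,\dots,H_l\in\cL$, and let $g_s$ be the composite of their flows at the times $s_1,\dots,s_l$. For $s$ in a small complex polydisc, $g_s$ maps $X_\rho$ into $X_{2\rho}$. For $H\in\cL$, the Taylor coefficients of $H\circ g_s$ with respect to $s$ are iterated brackets. Hence
\begin{equation}\label{series}
H\circ g_s\ \text{ lies in the closure of $\cL$ for the norm }\|\cdot\|_\rho ,
\end{equation}
for real $s$ in a neighborhood of $0$ which does not depend on $H$.

We show first that $\cL+\R$ is dense in $L^2(X)$. By \eqref{series}, the orthogonal projection $P$ onto its closure commutes with the flows of $\cL$. Its Schwartz kernel is thus annihilated by the diagonal vector fields $(X_H,X_H)$. By the two point condition, the kernel is constant on the complement of the diagonal, which is connected. After subtraction of this constant we are left with a bounded operator which does not enlarge supports. Such an operator is multiplication by a function, and by invariance the function is constant. So $P$ is a scalar on the functions of mean zero. As $\cL$ contains non-constant functions, $P=1$.

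Choose now the $H_i$ so that their vector fields span every tangent space, and put
$$
Sf=\int\chi(s)\,f\circ g_s\,ds,
$$
where $\chi\geq0$ is a Gevrey function of integral one and small support. The map $(s,x)\mapsto(x,g_sx)$ is an analytic submersion near $s=0$, so $S$ has a Gevrey kernel. By the closed graph theorem, $|RSu|_2\le C_\chi\|u\|_{L^2}$. As the support of $\chi$ shrinks, $Sf$ tends to $f$ on some tube. By \eqref{R} we may thus fix $\chi$ so that $|R(Sf-f)|_2$ is small. Next choose $H\in\cL$ so close to $f$ in $L^2$, modulo constants, that $|RS(H-f)|_2$ is small. Finally, by \eqref{series}, $SH$ is a limit of elements of $\cL$ for $\|\cdot\|_\rho$. Another application of \eqref{R} finishes the proof.
\end{proof}

\section{The density criterion}

The following is our second main result.

\begin{theorem}\label{crit}
Let $(X,\omega)$ be a closed connected simply connected analytic symplectic manifold. Let $H_1,\dots,H_l$ be analytic functions which generate a Lie algebra satisfying the two point condition. Then for every small $\rho>0$ there is an $\epsilon>0$ with the following property. Suppose that $\omega'$ is an analytic symplectic form, that $0<t<\epsilon$, and that $\gamma_1,\dots,\gamma_l$ are analytic diffeomorphisms preserving $\omega'$, with
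$$
\|\omega'-\omega\|_{3\rho}<\epsilon,\qquad\|\gamma_i-\id-tX_{H_i}\|_{3\rho}\le\epsilon t .
$$
Then $\gamma_1,\dots,\gamma_l$ generate a dense subgroup of $\Ham(X,\omega')$.
\end{theorem}

We prepare the proof with an inductive step. Let $\Lambda$ be a group of analytic diffeomorphisms preserving a form $\omega'$ near $\omega$. The symbols $h$, $\delta$, $R$ and $*$ now refer to $\omega'$. For $1\le\sigma\le2$ and $\rho\le\rho_1\le2\rho$, consider the following property of $\Lambda$.

\medskip
\noindent$P(k,\sigma,\rho_1)$: \emph{There are numbers $0<\eta\le s$, with $s^3\le e^{-k}\eta^2$, such that for every $F$ of degree at most $k$ with $|F|_\sigma\le1$ there is a $\gamma\in\Lambda$ with}
$$
\|\gamma-\id\|_{\rho_1}\le s,\qquad h(\gamma)=\eta\,\delta(F+E),\qquad|E|_\sigma\le\tfrac12 .
$$

\noindent The conditions on $\eta$ and $s$ imply that $s^2\le e^{-k}\eta$ and $s\le e^{-k}$.

\begin{lemma}\label{step}
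There is a number $k_0$, independent of $\Lambda$ and of $\omega'$ near $\omega$, with the following property. Let $k\geq k_0$, $\sigma-2k^{-1/4}\geq1$ and $\rho_1-3/k\geq\rho$. Suppose that $P(k,\sigma,\rho_1)$ holds, and put $J=\lceil k^{3/4}\rceil$, $\eta_1=2^J\eta$ and $s_1=2^{J+1}s$.
\begin{enumerate}
\item For every $F$ with $|F|_\sigma\le1$, of any degree, there is a $\gamma\in\Lambda$ with
$$
\|\gamma-\id\|_{\rho_1-1/k}\le s_1,\qquad h(\gamma)=\eta_1\,\delta(F+T+U),
$$
where $T$ has only frequencies $|\xi|>k$, and where $|T|_\sigma\le3|F|_\sigma$ and $|U|_\sigma\le2^{1-J}$.
\item $P(\tfrac32k,\ \sigma-k^{-1/4}-k^{-1/2},\ \rho_1-3/k)$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $|F|_\sigma\le2^{-J}$, take $\gamma=\id$ and $U=-F$. Otherwise let $2^{-q-1}<|F|_\sigma\le2^{-q}$, with $0\le q<J$. Write $F=2^{-q}F_q+T'$, where $F_q$ has degree at most $k$ and $T'$ has only higher frequencies. Given $F_i$ of degree at most $k$ and norm at most one, choose $\gamma_i$ and $E_i$ as in $P(k,\sigma,\rho_1)$, and split $E_i=-\frac12F_{i+1}+T_i$ in the same way. Then $|F_{i+1}|_\sigma\le1$ and $|T_i|_\sigma\le\frac12$. The product
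$$
\gamma=\prod_{i=q}^{J-1}\gamma_i^{\,2^{J-i}}
$$
has fewer than $2^{J+1}$ factors, so Lemma \ref{calc} bounds its distance from the identity. The sum of the hamiltonians of the factors telescopes:
$$
\sum2^{J-i}h(\gamma_i)=\eta_1\,\delta\Big(F-T'+\sum2^{-i}T_i-2^{-J}F_J\Big).
$$
Put $T=-T'+\sum2^{-i}T_i$. Its norm is at most $|F|_\sigma+2^{-q}\le3|F|_\sigma$. By \eqref{ham} and \eqref{R}, $h(\gamma)$ differs from this sum by $\eta_1\delta U'$, where
$$
|U'|_2\le Cs_1^2/\eta_1\le C2^Je^{-k}\le2^{-J}.
$$
Put $U=U'-2^{-J}F_J$.

(2) Let $\sigma_1=\sigma-k^{-1/4}$ and $\sigma_2=\sigma_1-k^{-1/2}$. Let $\Phi$ have degree at most $\frac32k$, with $|\Phi|_{\sigma_2}\le1$. Then $\delta\Phi$ is a sum of at most $k^C$ terms $c\,D_a\cos(\xi\cdot y+\theta)$, and the sum of the numbers $|c|\,e^{\sigma_2\sqrt{|\xi|}}$ is at most one. By Lemma \ref{half}, each term is a sum of at most $C$ brackets $\{\delta(cF),\delta F'\}$. We consider one of these, and we put $m=|\xi|/2\le\frac34k$.

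Let $M=e^{3\sqrt k}$. Part (1) applies to $cF/M$ and to $F'/M$. It yields $\gamma,\gamma'\in\Lambda$ with
$$
h(\gamma)=\frac{\eta_1}M\,\delta(cF+E),\qquad h(\gamma')=\frac{\eta_1}M\,\delta(F'+E').
$$
For $\sigma'\le\sigma_1$, the part of $E'$ which comes from $T$ has $\sigma'$-norm at most
$$
Ce^{\sigma\sqrt m}e^{-(\sigma-\sigma')\sqrt k}=Ce^{\sigma'\sqrt m}e^{-(\sigma-\sigma')(\sqrt k-\sqrt m)} .
$$
Now $\sqrt k-\sqrt m\geq\sqrt k/8$. With $\vartheta=\exp(-k^{1/4}/8)$ we thus have, for all $\sigma'\le\sigma_1$,
$$
|E'|_{\sigma'}\le C\vartheta e^{\sigma'\sqrt m}+2^{1-J}M,\qquad|E|_{\sigma'}\le C|c|\vartheta e^{\sigma'\sqrt m}+2^{1-J}M .
$$
We insert these bounds, for $\sigma'=\sigma_1$ and $\sigma'=\kappa\sigma_1$, into \eqref{star}. Since $(1+\kappa)\sqrt m=\sqrt{|\xi|}$, the result is
\begin{equation}\label{err}
\big|(cF+E)*(F'+E')-cF*F'\big|_{\sigma_2}\le k^C\vartheta\,|c|\,e^{\sigma_1\sqrt{|\xi|}}+2^{-J}e^{C\sqrt k}.
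\end{equation}
Here $e^{\sigma_1\sqrt{|\xi|}}\le Ce^{\sigma_2\sqrt{|\xi|}}$. So the sum of the errors \eqref{err} over all the brackets is at most $k^C\vartheta+2^{-J}e^{C\sqrt k}$, which tends to zero as $k\to\infty$.

Let $\gamma''$ be the product of all the commutators $(\gamma,\gamma')$, and put $\eta'=(\eta_1/M)^2$. By Lemma \ref{calc}, $\|\gamma''-\id\|_{\rho_1-3/k}\le s'$, where $s'=k^Cs_1^2\geq\eta'$. By \eqref{ham} and \eqref{R}, $h(\gamma'')=\eta'\delta(\Phi+E'')$, where $E''$ is the sum of the errors \eqref{err} and of a term of norm at most
$$
k^Cs_1^3/\eta'\le e^{Ck^{3/4}}s^3/\eta^2\le e^{Ck^{3/4}-k}.
$$
Thus $|E''|_{\sigma_2}\le\frac12$ for large $k$. Finally
$$
s'^3/\eta'^2\le e^{Ck^{3/4}}(s^3/\eta^2)^2\le e^{Ck^{3/4}-2k}\le e^{-3k/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\Lambda$ be the group generated by the $\gamma_i$. For small $\epsilon$ the generators are $C^1$-close to the identity, so $\Lambda\subseteq\Ham(X,\omega')$. Put $k_j=(3/2)^jk_0$, and enlarge $k_0$ so that $\sum2k_j^{-1/4}<1$ and $\sum3/k_j<\rho$.

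We claim that $P(k_0,2,2\rho)$ holds when $\epsilon$ is small. The $F$ of degree at most $k_0$ with $|F|_2\le1$ form a compact set. Choose a finite $\frac18$-net in it. For each $F$ in the net, Lemma \ref{dense} provides an element $H$ of the Lie algebra generated by the $H_i$ with $|R(H-\delta F)|_2<\frac18$; here the brackets, $R$ and $\delta$ refer to $\omega$. Write $H=\sum c_wH_w$, where $H_w$ is an iterated bracket of $|w|$ generators. By Lemma \ref{calc}, the corresponding iterated commutator of the $\gamma_i$ has the form $\gamma_w=\id+t^{|w|}(X_{H_w}+O(\epsilon))$ on $X_{5\rho/2}$. Hence, for small $\eta>\epsilon$,
$$
\gamma=\prod_w\gamma_w^{\lfloor c_w\eta t^{-|w|}\rfloor}=\id+\eta\big(X_H+O(\eta+\epsilon/\eta)\big)\quad\text{on }X_{2\rho}.
$$
The constants depend only on the finitely many choices made so far. Take $\eta$ small and then $\epsilon$ much smaller. Then $\|\gamma-\id\|_{2\rho}\le s=C\eta$, and $s^3\le e^{-k_0}\eta^2$. Moreover $h(\gamma)=\eta\,\delta(F+E)$ with $E=R(h(\gamma)/\eta-\delta F)$, the operators now referring to $\omega'$. By \eqref{R} and continuity in the symplectic form, $|E|_2<\frac14$. Since every $F$ is within $\frac18$ of the net, the claim follows.

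We now keep $\Lambda$ fixed. By Lemma \ref{step}(2), property $P$ holds for every $k_j$, with parameters $\sigma\geq1$ and $\rho_1\geq\rho$. Let $F$ be a trigonometric polynomial with $|F|_2\le1$, and apply Lemma \ref{step}(1) at each stage. As $j\to\infty$, the errors $T$ and $U$ tend to zero in the norm $|\cdot|_{1/2}$, hence in $C^\infty$. The numbers $\eta_1$ and $s_1^2/\eta_1$ tend to zero as well. By \eqref{ham}, we obtain a sequence of elements of $\Lambda$ of the form
$$
\id+\eta_1\big(X_{\delta F}+o(1)\big)\quad\text{in }C^\infty .
$$
By Euler's method, the closure of $\Lambda$ contains the time one map of $\delta F$. Taking powers, we can drop the condition $|F|_2\le1$. By \eqref{R}, the functions $\delta F$ are dense among the smooth functions of mean zero. So the closure of $\Lambda$ contains all autonomous hamiltonian flows. Their finite products are dense in $\Ham(X,\omega')$.
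\end{proof}

\section{The Lie algebra of the local model}

Let $\cL$ be a finitely generated Lie algebra of analytic functions on $X$, and let $\mathcal G$ be the group generated by its flows. For $x\in X$, let $\mathfrak s_x$ be the complex Lie algebra of the Zariski closure of the image of the stabilizer $\mathcal G_x$ in $\mathrm{Sp}(T_xX)$. We identify the symplectic Lie algebra with the space of quadratic forms. Then $\mathfrak s_x$ contains the Hessians of those $H\in\cL$ which are critical at $x$.

\begin{proposition}\label{two}
Suppose that
\begin{enumerate}
\item the differentials of the functions in $\cL$ span every cotangent space;
\item for some $x$, the algebra $\mathfrak s_x$ acts irreducibly on $T_xX\otimes\C$.
\end{enumerate}
Then either $\cL$ satisfies the two point condition, or there are a sign $c=\pm1$ and a diffeomorphism $\phi\neq\id$ which commutes with $\mathcal G$ and satisfies $\phi^*\omega=c\,\omega$. In the latter case $H\circ\phi-cH$ is constant for $H\in\cL$, and it is zero for $H\in\{\cL,\cL\}$.
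\end{proposition}

\begin{proof}
We show first that $\cL+\R$ realizes all finite jets at all points. This part follows the classical analysis of Lie algebras of infinite type, cf.\ \cite{GQS}.

The algebra $\cL$ is infinite dimensional. Otherwise the $L^2$ product on $\cL$ would induce, by (1), a $\mathcal G$-invariant Riemannian metric. The stabilizer would then act through a unitary group, contrary to (2).

For $d\geq1$, let $\cJ_d\subseteq S^dT_x^*X$ consist of the Taylor terms of degree $d$ of those functions in $\cL+\R$ which vanish to order at least $d$ at $x$. By \eqref{series}, the group $\mathcal G$ permutes the spaces of finite jets of $\cL+\R$ at the various points. So $\cJ_d\otimes\C$ is an $\mathfrak s_x$-module. By (1), all partial derivatives of elements of $\cJ_d$ lie in $\cJ_{d-1}$, for $d\geq 2$. Since $\cL$ is infinite dimensional and consists of analytic functions, $\cJ_d\ne0$ for all $d$. The ideal of $S(T_xX)$ generated by the annihilator of $\cJ_2$ annihilates every $\cJ_d$, so it has infinite codimension. By the Nullstellensatz it has a complex zero $\ell\neq0$. This means that $\ell^2\in\cJ_2\otimes\C\subseteq\mathfrak s_x$.

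Let $\Omega$ be an irreducible component of the cone $\{\ell;\ \ell^2\in\mathfrak s_x\}$. It is invariant under the connected group with Lie algebra $\mathfrak s_x$, so by (2) it spans the complex cotangent space. For $0\ne\ell\in\Omega$, the transvections generated by $\ell^2$ move a general point of $\Omega$ along a full line parallel to $\ell$. Hence $\Omega$ is invariant under all translations, and $\mathfrak s_x$ is the whole symplectic Lie algebra. The symmetric powers are irreducible under this algebra, so $\cJ_d=S^dT_x^*X$ for all $d$. By (1), $\mathcal G$ is transitive, and the same holds at every point.

Now let $x\neq x'$ be any two points, and let $\cL_x$ be the subalgebra of functions critical at $x$. It has codimension $2p$. By Nagano's theorem \cite{Na}, the orbits of a Lie algebra of analytic vector fields are immersed submanifolds whose tangent spaces are spanned by the algebra. Let $Z$ be the orbit of $\cL_x$ through $x'$. If $Z$ is open, the two point condition holds at $(x,x')$.

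Suppose that $0<\dim Z<2p$. Choose a function $f$ which vanishes on the germ of $Z$ at $x'$, with $df(x')\ne0$. Since $\cL$ has all jets at $x'$, the map $H\mapsto\{f,H\}|_Z$ has infinite dimensional image. But it vanishes on $\cL_x$, a contradiction.

Suppose finally that $Z$ is a point. Then $\cL_x=\cL_{x'}$. The $\mathcal G$-orbit of $(x,x')$ has dimension $2p$, and both projections from it to $X$ are local diffeomorphisms. They intertwine complete vector fields which span the tangent spaces, so they are coverings. As $X$ is simply connected, the orbit is the graph of a diffeomorphism $\phi\neq\id$ commuting with $\mathcal G$. The form $\phi^*\omega$ is $\mathcal G$-invariant, hence equal to $c\,\omega$ for a constant $c$. Comparison of volumes gives $c=\pm1$. It follows that $H\circ\phi-cH$ is constant, and that $\{H,H'\}\circ\phi=X_H(H'\circ\phi)=c\{H,H'\}$.
\end{proof}

Let now $\cL$ be the Lie algebra generated by the $H_{ij}$ on the local model. By Proposition \ref{der} and Theorem \ref{crit}, a regular $\lambda$ is universal as soon as $\cL$ satisfies the two point condition. So it remains to verify (1) and (2) in Proposition \ref{two} and to exclude $\phi$.

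\begin{proof}[Proof of Theorem \ref{main}(1)]
Identify $\g$ with $\R^3$ and its vector product. For distinct indices, $\{H_{ij},H_{jk}\}=\pm\det(x_i,x_j,x_k)$. Scalar products and determinants generate the $\mathrm{SO}(3)$-invariant polynomials \cite{We}, and $\mathrm{SO}(3)$ acts freely on the polygons. Hence the functions in $\cL$ embed $X(\lambda)$. This gives (1).

The planar polygons are the fixed points of the antisymplectic involution given by a reflection. So there is a non-planar polygon $x$. Near $x$ a polygon depends smoothly on its Gram matrix, so the $dH_{ij}(x)$ span the cotangent space. When $x_i$ and $x_j$ are parallel, $dH_{ij}(x)=0$. Call the other pairs independent. Each independent pair extends to a basis of $\R^3$ taken from the $x_k$, and any two such bases are joined by exchanges of one vector at a time. Hence any two independent pairs are joined by a chain of such pairs in which consecutive functions have non-zero bracket at $x$.

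Put $L=|x_i+x_j|$, so that $H_{ij}=\frac12L^2+\text{const}$. The flow of $H_{ij}$ rotates $x_i$ and $x_j$ about their sum, with angular velocity $L$. For an independent pair, its map at time $2\pi/L(x)$ fixes $x$, and its derivative there is a non-trivial transvection along $X_{H_{ij}}(x)$. So $dH_{ij}(x)^2\in\mathfrak s_x$. A non-zero invariant subspace is not annihilated by all the $dH_{ij}(x)$, and hence contains the vector $X_{H_{ij}}(x)$ of some independent pair. By the chains above it contains all of them. This gives (2).

Let $\phi$ be as in Proposition \ref{two}. If $c=1$, integration shows that $\phi$ preserves every function in $\cL$, so that $\phi=\id$. If $c=-1$, take a pair for which $L$ is not constant; then $L^2\circ\phi=\text{const}-L^2$. At a general point $z$, both $2\pi/L(z)$ and $2\pi/L(\phi z)$ are periods of the non-constant trajectory through $z$. So $L(\phi z)/L(z)$ is rational, and hence locally constant. The two relations together force $L$ to be locally constant, a contradiction.
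\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $W$ be the set of solutions $z=(x_2,\dots,x_n)$ of $x_2+\dots+x_n=0$, with $x_i\in\cO_i$. Every $z\in W$ generates $\g$. Indeed, a proper invariant subspace of $\C^r$ would give a forbidden relation between the eigenvalues. So the subalgebra generated is irreducible, hence semisimple, and it belongs to a closed subgroup. By genericity this subgroup contains the maximal torus determined by $x_2$, so it is $G$. Thus $B=W/G$ is a closed manifold, of dimension $(n-1)(r^2-r)-2(r^2-1)>0$. For small $\varepsilon$, the spaces
$$
Q_\varepsilon=\{(\xi,x_2,\dots,x_n);\ \xi\in\cO_1,\ x_i\in\cO_i,\ \varepsilon\xi+x_2+\dots+x_n=0\}/G
$$
form a smooth proper family. For $\varepsilon>0$ they are the local models in question, which are therefore regular. The space $Q_0$ is a bundle over $B$ with fibre $\cO_1$.

Let $u$ be a Lie polynomial in $n-1$ variables without linear term. Substitute $H_{12},\dots,H_{1n}$ into $u$. By induction on the degree, and with the appropriate sign of the bracket, the result is $\langle x_1,u(x_2,\dots,x_n)\rangle$ up to terms of order two in $x_1=\varepsilon\xi$. After division by $\varepsilon$ we obtain functions $f_u^\varepsilon\in\{\cL,\cL\}$ on $Q_\varepsilon$. They extend smoothly to $\varepsilon=0$, with
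$$
f_u^0=\langle\xi,u(z)\rangle .
$$
We need two facts about the maps $u\colon W\to\g$. Since $\g$ is perfect, it suffices to prove them for all Lie polynomials.

(a) \emph{If $z,z'\in W$ are not conjugate, the pairs $(u(z),u(z'))$ fill $\g\oplus\g$.} Otherwise they form the graph of an automorphism of $\g$. This automorphism is not inner. An outer automorphism carries $\cO_2$ to $-\cO_2$, which by genericity differs from $\cO_2$.

(b) \emph{On a local section of $W\to B$, the maps $u$ realize all $2$-jets of maps to $\g$.} All values at the point $z$ occur. The differentials of those $u$ which vanish at $z$ form a $\g$-submodule of $\g\otimes T^*B$, necessarily of the form $\g\otimes U$. If $U$ annihilates a tangent vector $w$ of the section, then $u(z)\mapsto du(w)$ is a well defined derivation of $\g$. It is inner, so $w$ is tangent to the $G$-orbit, and $w=0$. Thus $U=T^*B$. Brackets of two maps vanishing at $z$ give the terms of second order.

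By (b), the $f_u^0$ realize all $1$-jets, values included, at every point of $Q_0$. By (a), and since $\cO_1\neq-\cO_1$, the evaluations at two distinct points are linearly independent. Hence finitely many of the $f^0_u$ are the homogeneous coordinates of an embedding of $Q_0$ in a real projective space. The same functions $f_u^\varepsilon$ embed $Q_\varepsilon$ for small $\varepsilon$. This gives (1), and it excludes $\phi$.

Suppose that (2) fails for a sequence $\varepsilon\to0$. Choose points $q_\varepsilon\in Q_\varepsilon$ tending to a point $q_0=(\xi_0,z)$. Let $V_\varepsilon$ be a proper non-zero invariant subspace of the complex tangent space at $q_\varepsilon$, and let $V_\varepsilon'$ be its symplectic orthogonal. The Hessian of every function in $\cL$ which is critical at $q_\varepsilon$ vanishes on $V_\varepsilon\times V'_\varepsilon$. Along a subsequence, these spaces converge to non-zero spaces $V,V'$ with $\dim V+\dim V'=\dim Q_0$. If $f_u^0$ is critical at $q_0$, we can make $f_u^\varepsilon$ critical at $q_\varepsilon$ by adding a combination, with coefficients tending to zero, of the finitely many functions above. So the Hessian of $f_u^0$ vanishes on $V\times V'$.

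By (b), these Hessians include all products $\ell\ell'$ with $\ell\in T^*B$ and $\ell'\in T^*Q_0$. Hence $\ell(v)v'+\ell(v')v=0$ for $v\in V$ and $v'\in V'$. Applying $\ell$, we see that $\ell(v)\ell(v')=0$, and then that $\ell$ vanishes on $V$ and on $V'$. So both spaces are tangent to the fibre $\cO_1$. Take finally $u$ with value $\xi_0$ and zero differential at $z$. On the fibre, $f_u^0=\langle\xi,\xi_0\rangle$ has a non-degenerate maximum at $\xi_0$. Therefore $\dim V+\dim V'\le\dim\cO_1<\dim Q_0$, a contradiction.
\end{proof}

\section{Orbits, invariant measures, and pseudo-Anosov classes}

Let $N=N(t\lambda')$ be one of the moduli spaces provided by Theorem \ref{main}, with $t$ small. For a partition of $\{1,\dots,m\}$, the corresponding \emph{diagonal} of $N^m$ consists of the tuples which are constant on each block. It is a power of $N$ and carries a Liouville measure.

\begin{corollary}\label{dyn}
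\begin{enumerate}
\item For every $m$, the closure of the $\Gamma$-orbit of a point of $N^m$ is the smallest diagonal containing it. Every finite $\Gamma$-invariant measure on $N^m$ is a linear combination of the Liouville measures of the diagonals.
\item The representation of $\Gamma$ on the square integrable functions of mean zero on $N$ is irreducible.
\item Every measure preserving automorphism of $N$ is a limit, in measure, of mapping classes.
\end{enumerate}
\end{corollary}

\begin{proof}
By density, we may replace $\Gamma$ by $\Ham(N)$ in each statement. The orbits of $\Ham(N)$ on $N^m$ are the diagonals with all smaller diagonals removed. The hamiltonian vector fields span their tangent spaces and preserve their volumes. This gives (1). The argument with the Schwartz kernel in the proof of Lemma \ref{dense} gives (2). That hamiltonian diffeomorphisms approximate every measure preserving automorphism in measure follows from Katok's Basic Lemma \cite{Ka}.
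\end{proof}

\begin{corollary}
Every normal subgroup of $\Gamma$ which acts non-trivially on $N$ is dense, and so is every subgroup of finite index. In particular Corollary \ref{dyn} holds for these groups. Every hamiltonian diffeomorphism of $N$ is a limit of pseudo-Anosov classes.
\end{corollary}

\begin{proof}
The closure of the image of a normal subgroup is normal in $\Ham(N)$, and $\Ham(N)$ is simple by Banyaga's theorem \cite{Ba}. A subgroup of finite index contains a normal one, which acts non-trivially. The intersection of two dense normal subgroups contains their commutators, so it is again dense.

For $n=4$, the group $\Gamma$ is free of rank two. Its reducible elements are the powers of Dehn twists, and the non-trivial ones survive in the abelianization. So every non-trivial element of the dense subgroup $[\Gamma,\Gamma]$ is pseudo-Anosov.

For $n\geq5$, consider the kernel of the homomorphism which forgets the $i$-th puncture. It contains the generators $A_{ij}$ which involve $i$. For some $j$ the function $H_{ij}$ is not constant: for $r=2$ take an independent pair, and for $r\geq3$ a pair containing the index $1$. So each of these kernels is dense, and so is their intersection. By Whittlesey's theorem \cite{Wh}, every non-trivial element of this intersection is pseudo-Anosov.
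\end{proof}

Thus every kind of dynamics which persists on a non-empty open subset of $\Ham(N)$ is shown by some pseudo-Anosov class. For instance, there are such classes with a set of KAM tori of positive measure, and these do not act ergodically.

\section{An example}

Take $G=\SU(2)$, and let $|\lambda_n|$ be slightly smaller than $|\lambda_1|+\dots+|\lambda_{n-1}|$. Then $\lambda$ is regular. The tuples $(x_1,\dots,x_{n-1})$ whose sum points in a fixed direction form a symplectic manifold of dimension $2(n-2)$. The circle of rotations about this direction acts on it, with momentum $|x_1+\dots+x_{n-1}|$. The momentum has an isolated maximum at the straight configuration, and the action is free near it, apart from that point. The space $X(\lambda)$ is the reduction at a level just below this maximum. By the equivariant Darboux theorem it is $\C\mathrm P^{n-3}$, with a multiple of the Fubini--Study form. The second Betti number is one, so by Proposition \ref{der} and Moser's theorem the same holds for $N(t\lambda)$. Theorem \ref{main} therefore gives the following.

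\begin{corollary}
For every $n\geq4$, the pure mapping class group of the sphere with $n$ punctures, and hence the pure braid group on $n-1$ strands, acts on $\C\mathrm P^{n-3}$ as a dense group of hamiltonian diffeomorphisms.
\end{corollary}

For $n=4$, the moduli space is the compact component of a real affine cubic surface, and $\Gamma$ is generated by two polynomial automorphisms of that surface, the monodromy transformations of the sixth Painlev\'e equation \cite{CL}. For small regular parameters, the words in these two maps thus approximate every diffeomorphism of the sphere which preserves its area form.

For $n=6$, the group $\Gamma$ is the level two subgroup of the mapping class group of a closed surface of genus two, divided by the hyperelliptic involution \cite{Bi}. It also acts on the moduli space of flat $\SU(2)$-connections on that surface, which is homeomorphic to $\C\mathrm P^3$. This second action preserves the singular smooth structure described in \cite[Section 8]{Hu}, and with it a Kummer surface and its sixteen nodes. The action constructed here, of the same group on the same topological space, is smooth for the standard structure and leaves no non-empty proper closed subset invariant.

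\end{document}
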